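\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]
\newtheorem{Lma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theTh}{\Roman{section}.\arabic{Th}}
\renewcommand{\theLm}{\Roman{section}.\arabic{Lm}}
\renewcommand{\theRm}{\Roman{section}.\arabic{Rm}}
\renewcommand{\theLma}{A.\arabic{Lma}}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vP}{\vec{\Phi}}
\newcommand{\vS}{\vec{\Psi}}
\newcommand{\vH}{\vec{H}}
\newcommand{\vw}{\vec{w}}
\newcommand{\II}{\vec{\mathbb I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pr}{\mathbf{p}}
\newcommand{\fin}{\hfill$\Box$}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ind}{Ind}
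\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Semi-Continuity of the Index in the Viscosity Method beyond Struwe's Entropy Condition.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that critical points of the viscous approximation of the area, with bounded energy, bubble tree converge to a branched minimal surface, and that the Morse index is lower semi-continuous, as soon as the viscous energy tends to zero. This removes Struwe's entropy condition, and the remaining hypothesis is necessary for the convergence of the energies. The proof rests on a Palais--Smale property of the area itself. We then show that the upper semi-continuity of index plus nullity is false, even under the entropy condition. In the absence of branching and of change of topology, we find the exact rate of decay of the viscous energy which restores it.}

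\medskip

\noindent{\bf Math. Class. 49Q05, 53A10, 58E12}

\section{Introduction}

Let $M^m$ be a closed submanifold of $\R^Q$, with nearest point projection $\pi_M$, and let $\Sigma$ be a closed connected oriented surface. For an immersion $\vP:\Sigma\to M^m$ we write $g_{\vP}$ for the induced metric, $v_{\vP}$ for the area measure, $\II$ for the second fundamental form in $M^m$ and $\vH$ for its trace. The {\it viscosity method} of Rivi\`ere \cite{R1} produces minimal surfaces as limits, when $\sigma\to0$, of critical points of
\[
A^\sigma(\vP):=\Area(\vP)+\sigma^2F(\vP),\qquad F(\vP):=\int_\Sigma\big(1+|\II|^2\big)^2\,dv_{\vP}.
\]
These critical points are smooth after a change of parametrization (see \cite{KLL} and \cite[Section 3]{R3}), and our immersions are smooth unless otherwise stated. At a critical point, $\Ind^\sigma(\vP)$ is the maximal dimension of a space of variations on which $D^2A^\sigma$ is negative definite. Tangential variations lie in the kernel of $D^2A^\sigma$, and $\Null^\sigma(\vP)$ is the dimension of this kernel modulo tangential variations.

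A {\it branched minimal immersion} is a smooth weakly conformal harmonic map $\vS:S\to M^m$, defined on a closed Riemann surface and constant on no component. The surface $S$ may be disconnected or empty, and its genus is the sum of the genera of its components. We define $\Ind(\vS)$ by means of $D^2\!\Area$ and of variations supported away from the branch points. By the logarithmic cut-off of \cite[Section 4]{R3}, this restriction on the support does not affect the index. When $\vS$ is unbranched, $\Null(\vS)$ is the dimension of the space of normal Jacobi fields.

We say that $\vP_k$ {\it bubble tree converges} to $\vS$ if $\Area(\vP_k)\to\Area(\vS)$ and if there are a finite set $Z\subset S$, open sets $U_k$ exhausting $S\setminus Z$ and embeddings $\phi_k:U_k\to\Sigma$ such that, locally on $S\setminus Z$, the complex structure of $\phi_k^*g_{\vP_k}$ converges smoothly to that of $S$ and $\vP_k\circ\phi_k\to\vS$ strongly in $W^{1,2}$. The varifolds of the $\vP_k$ then converge to the varifold parametrized by $\vS$, with no additional multiplicity.

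The existing theory concerns critical points of bounded energy which satisfy {\it Struwe's entropy condition}
\be\label{entropy}
\sigma_k^2\,F(\vP_k)=o\left(\frac1{\log\sigma_k^{-1}}\right).
\ee
Under (\ref{entropy}) a subsequence converges to a branched minimal immersion with an integer multiplicity \cite{R1,R2,PR1}. The index is lower semi-continuous if this multiplicity is one \cite{R3}, and Pigati and Rivi\`ere \cite{PR2} proved that it always is. The logarithm pays for the errors which accumulate in the monotonicity formula between the scales $\sqrt{\sigma_k}$ and $1$. It is also assumed in the later versions of the theory, due to Pigati \cite{Pi} and to Gaia and Li \cite{GL}. Our main result removes it.

\begin{Th}\label{th-lsc}
Let $\sigma_k\to0$ and let $\vP_k:\Sigma\to M^m$ be critical points of $A^{\sigma_k}$ with bounded area, such that
\be\label{noent}
\sigma_k^2\,F(\vP_k)\longrightarrow0 .
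\ee
Then a subsequence bubble tree converges to a branched minimal immersion $\vS_\infty:S\to M^m$ with $\operatorname{genus}(S)\le\operatorname{genus}(\Sigma)$. Along this subsequence $A^{\sigma_k}(\vP_k)\to\Area(\vS_\infty)$ and
\be\label{lsc}
\Ind(\vS_\infty)\le\liminf_{k\to\infty}\Ind^{\sigma_k}(\vP_k).
\ee
\fin
\end{Th}

A disconnected $\Sigma$ can be treated one component at a time. For a bubble tree converging sequence, (\ref{noent}) is plainly necessary for the convergence of the energies.

The compactness part of Theorem~\ref{th-lsc} comes from a statement about the area alone. For $x,y\in\Sigma$ set
\[
d_{\vP}(x,y):=\inf\big\{\operatorname{diam}\vP(\gamma)\ ;\ \gamma\mbox{ is a path from $x$ to $y$ in }\Sigma\big\}.
\]
This is a distance. It is at least $|\vP(x)-\vP(y)|$ and at most the geodesic distance of $g_{\vP}$. For a scalar or vector valued function $X$ on $\Sigma$, let $\|X\|_{\vP}$ be the sum of $\sup|X|$ and of the Lipschitz constant of $X$ for $d_{\vP}$. We measure the failure of minimality by
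\[
\ep(\vP):=\sup\Big\{\int_\Sigma\vH\cdot X\,dv_{\vP}\ ;\ X:\Sigma\to\R^Q,\ \|X\|_{\vP}\le1\Big\}.
\]

\begin{Th}\label{th-ps}
Let $\vP_k:\Sigma\to M^m$ be immersions with bounded area such that $\ep(\vP_k)\to0$. Then a subsequence bubble tree converges to a branched minimal immersion of a surface of genus at most $\operatorname{genus}(\Sigma)$. \fin
\end{Th}

The main point of the proof is that, outside a set of small area, conformal coordinates are Lipschitz for $d_{\vP_k}$. They can therefore be used as test functions, and strong convergence follows. We use neither the regularity theory of \cite{R2,PR1} nor the multiplicity one theorem of \cite{PR2}. In particular we obtain a new proof that the limit is smooth and has multiplicity one.

\medskip

The natural complement to (\ref{lsc}) would be
\be\label{usc}
\limsup_{k\to\infty}\big(\Ind^{\sigma_k}+\Null^{\sigma_k}\big)(\vP_k)\le\big(\Ind+\Null\big)(\vS_\infty).
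\ee
Such an inequality holds for conformally invariant Lagrangians \cite{DGR}. For the viscosity method, the corresponding lower bound for minmax surfaces is raised in the introduction of \cite{PR2}, and upper semi-continuity is anticipated in \cite[Section 1.4]{MR2}. The following examples show that (\ref{usc}) fails under (\ref{entropy}), and also that (\ref{noent}) cannot be replaced by a smallness assumption.

\begin{Th}\label{th-ex}
Let $M^3=\R^3/\Z^3$. There are $c_0,C>0$ with the following property. For any $\sigma_k\to0$ in $(0,1)$ and any integers $1\le n_k\le c_0/\sqrt{\sigma_k}$, there are immersed tori $\vP_k$ of bounded energy, critical for $A^{\sigma_k}$, such that
\[
C^{-1}n_k\sqrt{\sigma_k}\le\sigma_k^2F(\vP_k)\le C\,n_k\sqrt{\sigma_k}\quad\mbox{and}\quad\Ind^{\sigma_k}(\vP_k)\ge n_k-2 .
\]
\begin{itemize}
\item[(i)] If $n_k\sqrt{\sigma_k}\to0$, then $\vP_k$ converges uniformly and strongly in $W^{1,2}$ to an embedded totally geodesic torus, of index $0$ and nullity $1$.
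\item[(ii)] If $n_k\sqrt{\sigma_k}$ has a positive limit, then no limit of the associated varifolds is rectifiable.\fin
\end{itemize}
\end{Th}

For $n_k\simeq\sigma_k^{-1/4}$, condition (\ref{entropy}) holds and the index tends to infinity. For $n_k\simeq\sigma_k^{-1/2}/\log\log\sigma_k^{-1}$, Theorem~\ref{th-lsc} applies although (\ref{entropy}) fails. The examples are cylinders over elastic curves. Elastic curves were used earlier by Michelat and Rivi\`ere \cite{MR1} to show that strong convergence may fail without any entropy assumption.

Our last result identifies the rate of decay under which (\ref{usc}) is true.

\begin{Th}\label{th-usc}
(i) Let $\sigma_k\to0$ and let $\vP_k$ be critical points of $A^{\sigma_k}$ which bubble tree converge to an unbranched minimal immersion $\vS_\infty$ of a surface diffeomorphic to $\Sigma$. If
\be\label{strong}
\sigma_k^2\,F(\vP_k)=o(\sigma_k),
\ee
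then both (\ref{lsc}) and (\ref{usc}) hold.

(ii) In $\R^4/\Z^4$, inequality (\ref{usc}) fails for a sequence which satisfies these assumptions with $O(\sigma_k)$ in place of $o(\sigma_k)$. \fin
\end{Th}

\begin{Rm}
We do not treat (\ref{usc}) under (\ref{strong}) in the presence of branch points or of a change of topology. The tori of Theorem~\ref{th-ex} are not obtained by a minmax, so they do not decide the minmax inequality of \cite{PR2}. Finally, the optimality of (\ref{noent}) concerns the convergence statement in Theorem~\ref{th-lsc}. We do not know whether (\ref{lsc}) can fail for a sequence which happens to bubble tree converge without satisfying (\ref{noent}). \fin
\end{Rm}

Section 2 proves Theorem~\ref{th-ps} and Section 3 deduces Theorem~\ref{th-lsc}. Sections 4 and 5 contain the proofs of Theorems~\ref{th-ex} and \ref{th-usc}. Three auxiliary lemmas are proved in the appendix.

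\section{A Proof of Theorem~\ref{th-ps}.}

We write $v_k$, $d_k$, $\|\cdot\|_k$, $\ep_k$ for the objects attached to $\vP_k$, and $\mu_k:=(\vP_k)_*v_k$. Unless otherwise stated, constants depend only on $M^m$ and on a bound $\Lambda$ for the areas. Let $\mathbb A$ be the second fundamental form of $M^m$ in $\R^Q$ and let $\mathbb A_k$ be its trace on the tangent plane of $\vP_k$. Since $\Delta\vP_k=\vH_k+\mathbb A_k$,
\be\label{weak}
\mathcal E_k(X):=\int_\Sigma\big[\langle d\vP_k,dX\rangle+\mathbb A_k\cdot X\big]\,dv_k\quad\mbox{satisfies}\quad|\mathcal E_k(X)|\le\ep_k\|X\|_k .
\ee
After extraction the varifolds of the $\vP_k$ converge to a varifold $V$, with mass measure $\mu$. By (\ref{weak}), $V$ is stationary in $M^m$. The monotonicity formula \cite{Al1} gives a constant $K$ such that
\be\label{up}
\mu(\overline B_r(p))\le Kr^2\qquad\mbox{for all }p\in\R^Q,\ r>0 .
\ee

We begin with a Michael--Simon inequality which tolerates the error $\ep_k$. It is proved by projecting onto planes. This method goes back to Almgren and has recently been developed for anisotropic integrands in \cite{DP,FT,DGPR}, where closely related estimates can be found.

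\begin{Lm}\label{lm-sob}
There are $a_0,C_0>0$ such that, if $\chi\ge0$, $\|\chi\|_k<\infty$ and $v_k(\{\chi>0\})\le a_0$, then
\[
\int_\Sigma\chi\,dv_k\le C_0\,v_k(\{\chi>0\})^{1/2}\int_\Sigma|d\chi|\,dv_k+C_0\,\ep_k\|\chi\|_k .
\]
\fin
\end{Lm}

\pf{Proof of Lemma~\ref{lm-sob}.} Put $a:=v_k(\{\chi>0\})$ and assume $a\le1$. Let $\pr$ be the orthogonal projection onto a coordinate $2$-plane and let $J_\pr$ be the Jacobian of $\pr\circ\vP_k$. The set $E:=\pr\circ\vP_k(\{\chi>0\})$ has measure at most $a$. Let $\Gamma$ be the convex function associated to $E$ by Lemma~\ref{lm-convex}, let $\Gamma_\delta$ be a mollification of $\Gamma$, and take
\[
X:=\chi\,\nabla\Gamma_\delta(\pr\circ\vP_k).
\]
Then $\|X\|_k\le C\|\chi\|_k$. The $2\times2$ matrix $G:=d(\pr\circ\vP_k)\,d(\pr\circ\vP_k)^*$ satisfies $0\le G\le I$ and $\det G=J_\pr^2$, hence $G\ge J_\pr^2I$. As $D^2\Gamma_\delta\ge0$ and $|\nabla\Gamma_\delta|\le\sqrt a$,
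\[
\langle d\vP_k,dX\rangle\ge\chi\operatorname{tr}(G\,D^2\Gamma_\delta)-\sqrt a\,|d\chi|\ge\chi\,J_\pr^2\,\Delta\Gamma_\delta(\pr\circ\vP_k)-\sqrt a\,|d\chi| .
\]
We insert this in (\ref{weak}) and let $\delta\to0$. By the area formula, $J_\pr$ vanishes almost everywhere on the preimage of a null set. Since $\Delta\Gamma\ge1$ almost everywhere on $E$, we get
\[
\int_\Sigma\chi\,J_\pr^2\,dv_k\le C\sqrt a\int_\Sigma(|d\chi|+\chi)\,dv_k+C\ep_k\|\chi\|_k .
\]
The sum of the $J_\pr^2$ over all coordinate planes is $1$. We add these inequalities and, for $a$ small, absorb the term containing $\int\chi$. \fin

\begin{Lm}\label{lm-gap}
(i) For $p\in\supp\mu$ and $r\le1$ one has $\mu(B_r(p))\ge cr^2$. Consequently $V$ is rectifiable.

(ii) Let $f$ be the distance in $\R^Q$ to a set of at most two points, and let $\rho>0$. Let $\omega_k\subset\Sigma$ be open sets with $\limsup v_k(\omega_k)<a_0$ and $f\circ\vP_k\le\rho$ on $\p\omega_k$. Then
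\[
\limsup_{k\to\infty}v_k(\omega_k)\le C\rho^2\quad\mbox{and}\quad v_k\big(\omega_k\cap\{f\circ\vP_k>C\rho\}\big)\longrightarrow0 .
\]
\fin
\end{Lm}

\pf{Proof of Lemma~\ref{lm-gap}.} (i) Let $m(t):=\mu(B_t(p))>0$. Apply Lemma~\ref{lm-sob} to $\chi=\min\{1,(t+h-|\vP_k-p|)_+/h\}$, let $k\to\infty$ and then $h\to0$. This gives $m\le C_0\sqrt m\,m'$ at almost every $t$ such that $m(t)<a_0$. As $m$ is monotone, $m(t)\ge\min\{a_0,t^2/4C_0^2\}$. Rectifiability follows from Allard's theorem \cite{Al1}.

(ii) We may assume that the images of $v_k|_{\omega_k}$ under $\vP_k$ converge to a measure $\tilde\mu\le\mu$. Set $m(t):=\tilde\mu(\{f>t\})$. For $t>\rho$ and $h>0$ take
\[
\chi:={\bf 1}_{\omega_k}\,\min\{1,(f\circ\vP_k-t)_+/h\}.
\]
This function is $1/h$-Lipschitz for $d_k$, because a path leaving $\omega_k$ meets $\p\omega_k$, where $f\circ\vP_k\le\rho$. If $t$ and $t+h$ avoid a countable set, Lemma~\ref{lm-sob} gives
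\be\label{ode}
m(t+h)\le C_0\sqrt{m(t)}\ \frac{m(t)-m(t+h)}h .
\ee
Choose first $t,h\in(\rho,2\rho)$. By (\ref{up}), $\mu(\{f\le4\rho\})\le C\rho^2$, so that (\ref{ode}) yields $m(t)\le C\rho^2+C\rho\sqrt{m(t)}$. Hence $m(t)\le C\rho^2$, and the total mass of $\tilde\mu$ is at most $C\rho^2$. Next, letting $h\to0$ in (\ref{ode}) gives $(\sqrt m)'\le-1/2C_0$ almost everywhere on $\{t>\rho\,;\,m(t)>0\}$. Hence $m(C\rho)=0$. \fin

\medskip

The next lemma transfers (\ref{up}) to the measures $\mu_k$, at all scales and at most points.

\begin{Lm}\label{lm-dens}
Let $\mathcal B_k$ be the set of $q\in\R^Q$ such that $\mu_k(B_r(q))>3Kr^2$ for some $r>0$. Then $\mu_k(\mathcal B_k)\to0$. \fin
\end{Lm}

\pf{Proof of Lemma~\ref{lm-dens}.} Let $\beta\le\mu$ be a weak limit of $\mu_k|_{\mathcal B_k}$ along a subsequence. At $\mu$-almost every $p$, the varifold $V$ has a tangent plane $\Pi$ with a multiplicity $\theta\le K/\pi$. We claim that $\beta(B_s(p))=o(s^2)$ at such a point. By Lemma~\ref{lm-gap}(i) and the differentiation theorem for measures, the claim gives $\beta=0$.

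Suppose that $\beta(B_{s_i}(p))\ge2\kappa s_i^2$ for some $\kappa>0$ and $s_i\to0$. Dilate by $1/s_i$ about $p$ the varifold of $\vP_{k_i}$, and call $\tilde V_i$, $\tilde\mu_i$, $\tilde{\mathcal B}_i$ the dilated objects. By weak convergence and (\ref{up}), we can take $k_i$ so large that
\[
\tilde V_i\to\theta|\Pi|,\qquad\ep_{k_i}/s_i^2\to0,\qquad\tilde\mu_i(\tilde{\mathcal B}_i\cap B_1)\ge\kappa,
\]
and that $\tilde\mu_i(B_r(q))\le2Kr^2$ for all $q$ and all $r\ge1$. By (\ref{weak}), for $Y$ supported in $B_3$,
\[
\Big|\int\dv_PY\,d\tilde V_i(q,P)\Big|\le C\big(\ep_{k_i}/s_i^2+s_i\big)\|Y\|_{C^1}.
\]
Let $\pr$ be the orthogonal projection onto $\Pi$. Let $\zeta\in C_c^\infty(B_3,[0,1])$ be equal to $1$ on $B_2$, and set $f_i:=\pr_*(\zeta\tilde\mu_i)$. These measures converge weakly to the function $f:=\theta\zeta|_\Pi$. Take $Y=\zeta\,\xi\circ\pr$, where $\xi$ is a vector field on $\Pi$. Since $\int\zeta|P-\Pi|\,d\tilde V_i\to0$, we obtain
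\[
\Big|\int\dv\xi\,df_i\Big|\le o(1)\|D\xi\|_\infty+C\|\xi\|_\infty .
\]
By Lemma~\ref{lm-allard}, the total variation $\|f_i-f\|$ tends to $0$.

Let $q\in\tilde{\mathcal B}_i\cap B_1$. Then $\tilde\mu_i(B_r(q))>3Kr^2$ for some $r<1$. So $f_i$ gives mass more than $3Kr^2$ to the disc of radius $r$ about $\pr(q)$, while $f$ gives it mass at most $Kr^2$. By the Hardy--Littlewood maximal inequality, $\pr(q)$ lies in a set $N_i$ of measure at most $C\|f_i-f\|$. Therefore $\kappa\le f_i(N_i)\le\|f_i-f\|+\theta|N_i|\to0$, a contradiction. \fin

\medskip

In the next two lemmas, $D$ is the unit disc, $\psi_k:D\to(\Sigma,g_{\vP_k})$ are conformal embeddings, and $u_k:=\vP_k\circ\psi_k$. The following lemma is the heart of the proof. Length-area arguments under an upper area bound are familiar from the uniformization of metric surfaces, see \cite{Ra}.

\begin{Lm}\label{lm-test}
Let $\varphi\in C_c^\infty(D)$, $\xi\in C_c^\infty(D,\R^Q)$ and $X_k:=\varphi\,u_k+\xi$. Then
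\[
\int_D\big[\nabla u_k\cdot\nabla X_k+\mathbb A(u_k)(\nabla u_k,\nabla u_k)\cdot X_k\big]\,dx\longrightarrow0 .
\]
\fin
\end{Lm}

\pf{Proof of Lemma~\ref{lm-test}.} Let $\varphi_k$ be $\varphi\circ\psi_k^{-1}$, extended by $0$ to $\Sigma$. By conformal invariance and linearity, it suffices to prove that $\mathcal E_k(\varphi_kY_k)\to0$ when $Y_k$ is either $\vP_k$ or a fixed constant vector. Here constants may depend on $\varphi$.

Let $\ell_k$ be the image under $\psi_k$ of the Lebesgue measure of $D$, and let $\mathbf B_r(x)$ denote the open balls of $d_k$. Fix $L\ge1$. By the $5r$-covering lemma, the points $x$ such that $\ell_k(\mathbf B_r(x))>L^2v_k(\mathbf B_{5r}(x))$ for some $r$ lie in an open set of $v_k$-measure at most $\pi/L^2$. Let $E_k$ be the union of this set with $\vP_k^{-1}(\mathcal B_k)$. Lemma~\ref{lm-dens} gives
\be\label{bad}
\limsup_{k\to\infty}v_k(E_k)\le\pi/L^2 .
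\ee
Since $\vP_k(\mathbf B_r(x))\subset B_r(\vP_k(x))$, we have for $x\notin E_k$ and all $r>0$
\be\label{good}
v_k(\mathbf B_{2r}(x))\le Cr^2,\qquad\ell_k(\mathbf B_{2r}(x))\le CL^2r^2 .
\ee

We claim that $\varphi_k$ is $CL$-Lipschitz for $d_k$ on $\Sigma\setminus E_k$. Let $x,y\notin E_k$ and $r>d_k(x,y)$. We may assume that $x=\psi_k(z)$ with $z\in\supp\varphi$. Let $\delta$ be the smaller of $\operatorname{dist}(\supp\varphi,\p D)$ and $|z-\psi_k^{-1}(y)|$, the latter being $+\infty$ if $y\notin\psi_k(D)$. Then $|\varphi_k(x)-\varphi_k(y)|\le C\delta$.

There is a path from $x$ to $y$ inside $\mathbf B_r(x)$, and it meets each of the curves $\gamma_t:=\psi_k(\p B_t(z))$, $0<t<\delta$. Let $I_1$ be the set of $t\in(0,\delta)$ such that $\gamma_t\subset\mathbf B_{2r}(x)$, and let $I_2:=(0,\delta)\setminus I_1$. On the one hand,
\[
\pi|I_1|^2\le\int_{I_1}2\pi t\,dt\le\ell_k(\mathbf B_{2r}(x))\le CL^2r^2 .
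\]
On the other hand, for $t\in I_2$ the curve $\gamma_t$ goes from $\mathbf B_r(x)$ to the complement of $\mathbf B_{2r}(x)$. Its part inside $\mathbf B_{2r}(x)$ thus has $g_{\vP_k}$-length at least $r$. Write $\psi_k^*g_{\vP_k}=e^{2\lambda_k}|dx|^2$. By Fubini, Cauchy--Schwarz and (\ref{good}),
\[
r\,|I_2|\le\int_{\psi_k^{-1}(\mathbf B_{2r}(x))}e^{\lambda_k}\,dx\le\big[v_k(\mathbf B_{2r}(x))\,\ell_k(\mathbf B_{2r}(x))\big]^{1/2}\le CLr^2 .
\]
Hence $\delta=|I_1|+|I_2|\le CLr$, which proves the claim.

By McShane's extension and truncation, there is $\tilde\varphi_k$ equal to $\varphi_k$ outside $E_k$ with $\|\tilde\varphi_k\|_k\le CL$. By (\ref{weak}), $|\mathcal E_k(\tilde\varphi_kY_k)|\le CL\ep_k$. Moreover $\int_\Sigma|d\varphi_k|^2dv_k=\int_D|\nabla\varphi|^2dx$, so that
\[
|\mathcal E_k((\varphi_k-\tilde\varphi_k)Y_k)|\le C\int_{E_k}(|d\varphi_k|+L)\,dv_k\le C\,v_k(E_k)^{1/2}+CL\,v_k(E_k).
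\]
With (\ref{bad}) we get $\limsup|\mathcal E_k(\varphi_kY_k)|\le C/L$, and $L$ is arbitrary. \fin

\begin{Lm}\label{lm-strong}
Assume that $u_k\rightharpoonup u$ in $W^{1,2}(D)$ and that $\frac12|\nabla u_k|^2dx\rightharpoonup\nu$ as measures. Let $\mathcal S$ be the finite set of points of $\nu$-mass at least $a_0$. Then $u_k\to u$ strongly in $W^{1,2}_{loc}(D\setminus\mathcal S)$, and $u$ is smooth, weakly conformal and harmonic in $D$. \fin
\end{Lm}

\pf{Proof of Lemma~\ref{lm-strong}.} Let $z\in D\setminus\mathcal S$ and $\delta>0$. Choose $r$ so small that $\nu(\overline B_{2r}(z))<a_0$ and $\int_{B_{2r}(z)}|\nabla u|^2\le\delta^2$. By Fubini's theorem and Fatou's lemma, any subsequence has a further subsequence which converges uniformly to $u$ on a circle $\p B_t(z)$, $r<t<2r$, on which the oscillation of $u$ is at most $C\delta$. Lemma~\ref{lm-gap}(ii), applied to $\psi_k(B_t(z))$, gives a point $p$ such that
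\[
\int_{B_t(z)\cap\{|u_k-p|>C\delta\}}|\nabla u_k|^2\,dx\longrightarrow0 .
\]
Thus $(|u_k-p|-C\delta)_+\to0$ in $W^{1,2}_0(B_t(z))$, and $|u-p|\le C\delta$ almost everywhere in $B_t(z)$. As $\delta$ is arbitrary, $u$ is continuous on $D\setminus\mathcal S$. Let $\varphi\in C_c^\infty(D\setminus\mathcal S)$ be nonnegative. Covering its support by finitely many such discs, we also obtain
\[
\int_D\varphi\,|u_k-u|\,|\nabla u_k|^2\,dx\longrightarrow0 .
\]
For a smooth map $h$, Lemma~\ref{lm-test} with $X_k=\varphi(u_k-h)$ therefore gives
\[
\limsup_{k\to\infty}\int_D\varphi|\nabla u_k|^2\le\int_D\varphi\,\nabla u\cdot\nabla h+C_\varphi\sup_{\supp\varphi}|u-h| .
\]
Letting $h\to u$ uniformly and in $W^{1,2}$ on $\supp\varphi$ proves the strong convergence.

It follows that $u$ is weakly conformal and, by Lemma~\ref{lm-test} with $X_k=\xi$, weakly harmonic in $D\setminus\mathcal S$. So $u$ is smooth there \cite{He}, and the points of $\mathcal S$ are removable \cite{SU}. \fin

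\pf{End of the proof of Theorem~\ref{th-ps}.} Mark $n\ge3$ distinct points of $\Sigma$, depending on $k$. By the Deligne--Mumford theorem, a subsequence of the marked Riemann surfaces $(\Sigma,g_{\vP_k})$ converges to a stable nodal curve. We use the following standard description (see \cite[Chapter X]{ACG} and \cite{Hu}).

The normalization $S'$ of the limit has genus at most $\operatorname{genus}(\Sigma)$. If $Z$ is the set of points above the nodes, there are embeddings $\phi_k$ of an exhaustion of $S'\setminus Z$ into $\Sigma$ along which the complex structures converge smoothly. Each node corresponds to a collar $\{(z,w)\in D\times D\,;\,zw=t_k\}$ in $\Sigma$ with $t_k\to0$, and $z,w$ converge to local coordinates at the two points above the node. The collars and the image of a fixed compact subset of $S'\setminus Z$ cover $\Sigma$. If further points are marked, then along a subsequence the components of $S'$ persist and only spheres are added.

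After extraction, the maps $\vP_k\circ\phi_k$ and their area measures converge weakly. We apply Lemma~\ref{lm-strong} in isothermal coordinates for $\phi_k^*g_{\vP_k}$, which can be chosen to converge smoothly, and we remove the singularities at $Z$. The limit is a smooth weakly conformal harmonic map $\vS:S'\to M^m$, of area at most $\Lambda$. By monotonicity, each component on which $\vS$ is not constant has area at least $c(M^m)>0$. We choose $n$, the marked points and the subsequence so that the number of these components is maximal. This has the following consequence.
\begin{itemize}
\item[$(*)$] Consider discs $B_{r_k}(z_k)$ which shrink to a point of the nodal curve, either in one of the isothermal charts or in the coordinate $z$ of a collar with $r_k\le|z_k|/2$. Then the maps rescaled to $D$ have only constant weak limits.
\end{itemize}
Indeed, marking the points $z_k$ and $z_k\pm r_k/2$, slightly moved if necessary, adds a sphere with coordinate $(z-z_k)/r_k$.

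Suppose that the limiting area measure has an atom of mass at least $a_0$ in $S'\setminus Z$. Take a small neighborhood of the atom, in which the rest of this measure has mass less than $a_0/4$. Among the discs of area $a_0/2$ in this neighborhood choose one of least radius. These discs shrink to the atom. After rescaling the doubled discs to $D$, no atom of mass at least $a_0$ remains. By Lemma~\ref{lm-strong} the limit is not constant, contrary to $(*)$. So $\vP_k\circ\phi_k\to\vS$ strongly in $W^{1,2}_{loc}(S'\setminus Z)$.

Write a collar as a cylinder $(-T_k,T_k)\times S^1$, and let $T_k-|s_k|\to\infty$. By $(*)$ the maps translated by $s_k$ have only constant weak limits, and by the argument just given they converge strongly. Hence the area of $[s_k,s_k+1]\times S^1$ tends to $0$.

Choose $\delta_k\to0$ so slowly that the area outside the subcollars $\{|z|,|w|<\delta_k\}$ tends to $\Area(\vS)$. In these subcollars the bands of width one have uniformly vanishing area. Each band therefore contains a circle whose image has vanishing length. If the area of a subcollar did not tend to $0$, two such circles would bound, along a subsequence, a cylinder $\omega_k$ whose area has a limit in $(0,a_0)$. This contradicts Lemma~\ref{lm-gap}(ii), where $\rho$ can be taken arbitrarily small.

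Thus $\Area(\vP_k)\to\Area(\vS)$. Discarding the components on which $\vS$ is constant concludes the proof. \fin

\section{A Proof of Theorem~\ref{th-lsc}, the Lower Semi-Continuity of the Index.}

From now on $b:=(1+|\II|^2)^{1/2}$, so that $F=\int b^4\,dv$. We denote by $\nabla^2$ the Hessian of $\R^Q$-valued functions for the induced metric, and we note that $|\nabla^2\vP|\le Cb$. Derivatives of functionals in a direction $\vw$ are computed along $\pi_M(\vP+t\vw)$. For $D^2A^\sigma$ at a critical point the choice of the path is immaterial.

\begin{Lm}\label{lm-ps}
If $\vP$ is a critical point of $A^\sigma$, $0<\sigma<1$, then
\[
\ep(\vP)\le C\big[\Area(\vP)^{3/4}(\sigma^2F(\vP))^{1/4}+\sigma^2F(\vP)\big].
\]
\fin
\end{Lm}

\pf{Proof of Lemma~\ref{lm-ps}.} Let $\|X\|_{\vP}\le1$ and $r:=\sqrt\sigma$. Take a partition of unity $(\chi_j)$ of $\R^Q$ with $|D^l\chi_j|\le Cr^{-l}$ for $l\le2$, where $\chi_j$ is compactly supported in an open ball $B_j$ of radius $r$ and the balls have bounded overlap. Choose a point $x_{j,\omega}$ in each component $\omega$ of $\vP^{-1}(B_j)$ and set
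\[
Y:=\sum_{j,\omega}{\bf 1}_\omega\ \chi_j(\vP)\ X(x_{j,\omega}).
\]
The functions ${\bf 1}_\omega\chi_j(\vP)$ form a smooth finite partition of unity of $\Sigma$, and $|X-X(x_{j,\omega})|\le2r$ on $\omega$. Hence
\[
|Y-X|\le2r,\qquad|Y|+|dY|\le C,\qquad|\nabla^2Y|\le C(r^{-1}+b).
\]
The projection $\vw$ of $Y$ onto $T_{\vP}M^m$ satisfies the last two bounds as well, and $\vH\cdot\vw=\vH\cdot Y$. Criticality means that $\int\vH\cdot\vw\,dv=\sigma^2DF(\vP)\vw$. With $e:=\sigma^2b^4$, Lemma~\ref{lm-var} gives
\[
\int_\Sigma\vH\cdot X\,dv\le C\int_\Sigma\big[r\,b+\sigma^2b^3r^{-1}+\sigma^2b^4\big]dv=C\int_\Sigma\big[e^{1/4}+e^{3/4}+e\big]dv .
\]
We conclude by $e^{3/4}\le e^{1/4}+e$ and H\"older's inequality. \fin

\pf{Proof of Theorem~\ref{th-lsc}.} By Lemma~\ref{lm-ps} and Theorem~\ref{th-ps}, a subsequence bubble tree converges to some $\vS_\infty$, and the energies converge by (\ref{noent}). We now prove (\ref{lsc}) for any bubble tree converging sequence of critical points satisfying (\ref{noent}). The test fields are of the kind introduced in \cite[Section 4]{R3}.

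Pass to a subsequence realizing the $\liminf$. Let $\vw_1,\dots,\vw_N$ be independent variations on whose span $D^2\!\Area(\vS_\infty)$ is negative definite. This form is continuous on $W^{1,2}(S)$. After a logarithmic cut-off we may therefore assume that the $\vw_i$ vanish near $Z$ and near the branch points.

Cover their supports by finitely many coordinate discs $D_s$, such that $\vS_\infty$ embeds the closure of a larger concentric disc $D_s'\Subset S\setminus Z$. Let $\theta_s\in C_c^\infty(D_s)$ have sum $1$ on these supports. After extraction, there are discs $\omega_s$ between $D_s$ and $D_s'$ such that $\vP_k\circ\phi_k\to\vS_\infty$ uniformly on $\p\omega_s$. Choose smooth vector fields $Y_{i,s}$ on $M^m$ which vanish near $\vS_\infty(\p\omega_s)$ and satisfy $Y_{i,s}\circ\vS_\infty=\theta_s\vw_i$ on $\omega_s$. For large $k$,
\[
\vw_{i,k}:=\sum_s{\bf 1}_{\phi_k(\omega_s)}\ Y_{i,s}\circ\vP_k
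\]
is a smooth variation of $\vP_k$, with $|\vw_{i,k}|+|d\vw_{i,k}|\le C$ and $|\nabla^2\vw_{i,k}|\le Cb_k$, where $C$ does not depend on $k$. By Lemma~\ref{lm-var} and (\ref{noent}),
\[
\sigma_k^2\,|D^2F(\vP_k)(\vw_{i,k},\vw_{j,k})|\le C\sigma_k^2F(\vP_k)\longrightarrow0 .
\]

Split $\bigcup_s\omega_s$ into finitely many Borel sets $\Omega$, according to which of the $\omega_s$ contain a given point. Near each point of $\phi_k(\Omega)$, the field $\vw_{i,k}$ is the composition with $\vP_k$ of a vector field depending only on $i$ and $\Omega$. On $\phi_k(\Omega)$, the integrand of $D^2\!\Area(\vP_k)(\vw_{i,k},\vw_{j,k})$ with respect to $v_k$ is thus a fixed continuous function of the position and of the tangent plane. The strong $W^{1,2}$ convergence gives
\[
D^2\!\Area(\vP_k)(\vw_{i,k},\vw_{j,k})\longrightarrow D^2\!\Area(\vS_\infty)(\vw_i,\vw_j).
\]
So the matrix $D^2A^{\sigma_k}(\vP_k)(\vw_{i,k},\vw_{j,k})$ is negative definite for large $k$, and $\Ind^{\sigma_k}(\vP_k)\ge N$. \fin

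\section{A Proof of Theorem~\ref{th-ex}.}

We drop the index $k$. Let $\gamma$ be a closed curve in $\R^2/\Z^2$ of length $L$, parametrized by arclength, with $\gamma'=(\cos\theta,\sin\theta)$ and curvature $\kappa=\theta'$. For $\vP(s,t):=(\gamma(s),t)$, $t\in\R/\Z$, we have
\[
A^\sigma(\vP)=\int_0^LW(\kappa)\,ds,\qquad W(\kappa):=1+\sigma^2(1+\kappa^2)^2 .
\]
Averaging variations over the translations in $t$ shows that $\vP$ is critical as soon as $\gamma$ is critical for $\int W(\kappa)\,ds$.

\pf{Construction.} Let $\tau\in(1,2]$, $\lambda:=(1+\sigma^2)\tau$ and $h(\theta):=1-\tau\cos\theta$. Since $W''>0$, the equation
\be\label{pend}
(W'(\theta'))'=\lambda\sin\theta
\ee
is a planar Hamiltonian system, with first integral $\kappa W'-W+\lambda\cos\theta$. The zero level of this integral is
\be\label{level}
\sigma^2(2\kappa^2+3\kappa^4)=(1+\sigma^2)\,h(\theta).
\ee
It contains a periodic orbit on which $\theta$ oscillates between $\theta_0:=\arccos(1/\tau)$ and $2\pi-\theta_0$. As $0\le h\le3$ on this orbit, (\ref{level}) gives
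\be\label{kappa}
c\sqrt{h/\sigma}\le|\kappa|\le C/\sqrt\sigma .
\ee
By (\ref{pend}) we may take $W'(\kappa)/\lambda$ as second coordinate of $\gamma$. This coordinate is periodic and is bounded by $C\sqrt\sigma$. During one period the first coordinate increases by
\[
X(\tau)=2\int_{\theta_0}^{2\pi-\theta_0}\frac{\cos\theta}{|\kappa|}\,d\theta ,
\]
which depends continuously on $\tau$. By (\ref{kappa}),
\be\label{X}
X(\tau)\le C_\delta\sqrt\sigma\qquad\mbox{for }\tau\ge1+\delta .
\ee
On the other hand, (\ref{level}) gives $|\kappa|\le\theta/\sigma$ for $\theta\le\pi/2$, and the part of the integral where $\cos\theta\le0$ stays bounded. Hence $X(\tau)\to+\infty$ as $\tau\to1$, for fixed $\sigma$. So for $c_0:=1/C_1$ and $n\le c_0/\sqrt\sigma$ there is $\tau\in(1,2]$ with $X(\tau)=1/n$. Then $n$ periods form a closed curve $\gamma$, with $\int\cos\theta\,ds=1$ and $\int\sin\theta\,ds=0$.

On closed curves homotopic to $\gamma$, the energy differs by the constant $\lambda$ from
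\[
\mathcal L(\theta,L):=\int_0^L\big[W(\theta')-\lambda\cos\theta\big]\,ds .
\]
Equation (\ref{pend}) says that $\mathcal L$ is critical in $\theta$. Equation (\ref{level}) says that it is critical in $L$, once the interval is rescaled to a fixed one. So $\gamma$ is critical.

\pf{Energy and limits.} By (\ref{kappa}), and since $h\ge1$ on $[\pi/2,3\pi/2]$,
\[
L-\tau=\int_0^Lh\,ds=2n\int_{\theta_0}^{2\pi-\theta_0}\frac h{|\kappa|}\,d\theta\ \in\ [\,c\,n\sqrt\sigma,\ C\,n\sqrt\sigma\,].
\]
In particular $L$ is bounded. By (\ref{level}), $\sigma^2F(\vP)=\sigma^2L+\sigma^2\int(2\kappa^2+\kappa^4)\,ds$ is comparable to $n\sqrt\sigma$.

If $n\sqrt\sigma\to0$, then $\tau\to1$ by (\ref{X}). Hence $L\to1$ and $\int(1-\cos\theta)\,ds\to0$. After a translation, $\vP$ converges uniformly and strongly in $W^{1,2}$ to the torus $\{x_2=0\}$, whose Jacobi operator is the Laplacian. This proves (i).

If $n\sqrt\sigma$ has a positive limit, any limit varifold is still supported in $\{x_2=0\}$. By (\ref{kappa}), the part of $\gamma$ where $\theta\in[\pi/2,3\pi/4]$ has length at least $c\,n\sqrt\sigma$. So the limit gives positive mass to planes which are transverse to $\{x_2=0\}$, and it is not rectifiable. This proves (ii).

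\pf{The index.} Keep $L$ fixed. The second derivative of $\mathcal L$ in $\theta$ is
\[
J(\eta)=\int_0^L\big[W''(\kappa)\,\eta'^2+\lambda\cos\theta\ \eta^2\big]\,ds .
\]
Differentiating (\ref{pend}) shows that $\kappa$ solves the Jacobi equation of $J$. Cut $[0,L]$ into $n$ periods at zeros of $\kappa$. On each of them $\kappa$ vanishes at both ends and changes sign inside, so the first Dirichlet eigenvalue of $J$ is negative. Hence $J$ is negative definite on a space of dimension $n$, spanned by smooth functions with disjoint supports.

The closing conditions $\int\cos\theta=1$ and $\int\sin\theta=0$ have independent differentials, since $\theta$ is not constant. So a subspace of dimension at least $n-2$ is tangent to deformations of $\gamma$ through closed curves. Along these deformations the second derivative of $A^\sigma$ equals $J$. Thus $\Ind^\sigma(\vP)\ge n-2$. \fin

\section{A Proof of Theorem~\ref{th-usc}.}

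\begin{Lm}\label{lm-apriori}
Every critical point $\vP$ of $A^\sigma$, $\sigma>0$, satisfies
\[
\int_\Sigma b^6\,dv\le C\,F(\vP)^2\qquad\mbox{and}\qquad\int_\Sigma|\vH|^2\,dv\le C\,\big(\sigma F(\vP)\big)^2,
\]
where $C$ depends only on $M^m\subset\R^Q$. \fin
\end{Lm}

\pf{Proof of Lemma~\ref{lm-apriori}.} We take $\vH$ as a variation. Let $\nabla\II$ and $\Delta\II$ be computed with the normal connection. Then $|\vH|+|d\vH|\le C(|\nabla\II|+b^2)$. The normal part of $\nabla^2\vH$ differs from the normal Hessian of $\vH$ by $O(b^3)$. By Simons' identity \cite{Si}, it therefore equals $\Delta\II+O(b^3)$. Integration by parts gives $\int b^2\langle\II,\Delta\II\rangle\le-\int b^2|\nabla\II|^2$. By Lemma~\ref{lm-var} and Young's inequality,
\be\label{simons}
\int_\Sigma|\vH|^2=\sigma^2DF(\vP)\vH\le\sigma^2\Big[-3\int_\Sigma b^2|\nabla\II|^2+C\int_\Sigma b^6\Big].
\ee
In particular $\int b^2|\nabla\II|^2\le C\int b^6$. The Michael--Simon inequality \cite{MS} for the function $b^4$, followed by Cauchy--Schwarz, gives
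\[
\int_\Sigma b^8\le C\Big(\int_\Sigma b^3|\nabla\II|+b^5\Big)^2\le C\,F(\vP)\int_\Sigma b^6 .
\]
Since $(\int b^6)^2\le F(\vP)\int b^8$, we get the first estimate. The second follows from (\ref{simons}). \fin

\pf{Proof of Theorem~\ref{th-usc}(i).} Inequality (\ref{lsc}) was proved in Section 3. For (\ref{usc}) we may pass to subsequences. Constants may now depend on $\vS_\infty$.

\medskip

{\it Step 1: $F(\vP_k)$ is bounded.} By (\ref{strong}) and Lemma~\ref{lm-apriori}, $\int|\vH_k|^2dv_k\to0$. Let $P_k$ and $P_\infty$ be the orthogonal projections of $\R^Q$ onto the tangent planes of $\vP_k$ and $\vS_\infty$. By the Gauss equation and the Gauss--Bonnet theorem,
\[
\int_\Sigma|dP_k|^2dv_k=2\int_\Sigma\big(|\vH_k|^2+|\mathbb A_k|^2\big)\,dv_k-8\pi\chi(\Sigma).
\]
The same formula holds for $\vS_\infty$, which is unbranched, and $\chi(S)=\chi(\Sigma)$. By varifold convergence, $\int|dP_k|^2dv_k\to\int|dP_\infty|^2dv_\infty$.

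Let $U\Subset S\setminus Z$ be open. On $U$ the maps $P_k\circ\phi_k$ converge to $P_\infty$ in measure, hence weakly in $W^{1,2}$, by the conformal invariance of the Dirichlet integral. It follows that
\[
\limsup_{k\to\infty}\Big[\int_U|d(P_k\circ\phi_k-P_\infty)|^2dv_\infty+\int_{\Sigma\setminus\phi_k(U)}|dP_k|^2dv_k\Big]\le\int_{S\setminus U}|dP_\infty|^2dv_\infty .
\]
The right hand side is as small as we wish. Since $b_k^2\le1+|dP_k|^2$, the set $\{b_k>R\}$ has $v_k$-measure at most $C/R^2$. Moreover $\phi_k^*v_k\to v_\infty$ in total variation on $U$, and $dP_\infty$ is bounded. Therefore
\[
\limsup_{k\to\infty}\int_{\{b_k>R\}}b_k^2\,dv_k\le C/R^2 .
\]
By Cauchy--Schwarz and Lemma~\ref{lm-apriori}, for fixed $R$ and large $k$,
\[
F(\vP_k)\le R^4\Area(\vP_k)+\Big(\int_{\{b_k>R\}}b_k^2\Big)^{1/2}\Big(\int_\Sigma b_k^6\Big)^{1/2}\le CR^4+\frac CR\,F(\vP_k).
\]
Taking $R$ large shows that $F(\vP_k)$ is bounded. So is $\int b_k^6\,dv_k$, by Lemma~\ref{lm-apriori}.

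\medskip

{\it Step 2: convergence in $C^1$.} We use the theorem of Langer and Breuning \cite{La,Br}: immersions of a closed surface into a bounded subset of $\R^Q$, with bounded area and with second fundamental forms bounded in $L^4$, have a subsequence which converges after reparametrization to an immersion, in $C^1$ and weakly in $W^{2,4}$. So $\vP_k\circ\tau_k\to\vS'$ in $C^1$ for some diffeomorphisms $\tau_k$.

For a fixed metric on $\Sigma$ we have $|d(\tau_k^{-1}\circ\phi_k)|\le C|d(\vP_k\circ\phi_k)|$. Hence $\tau_k^{-1}\circ\phi_k$ has a weak limit which is a Lipschitz map $\tau:S\to\Sigma$, with $\vS'\circ\tau=\vS_\infty$. Both maps being immersions, $\tau$ is a local isometry for the induced metrics, hence a covering. The areas are equal, so $\tau$ is a diffeomorphism.

After reparametrization we can thus write $\vP_k=\pi_M(\vS_\infty+y_k)$, where the $y_k$ are smooth sections of the normal bundle $\mathcal N$ of $\vS_\infty$ and $y_k\to0$ in $C^1$. The second derivatives of $y_k$ are bounded pointwise by $Cb_k$.

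\medskip

{\it Step 3: the quadratic forms.} For a section $w$ of $\mathcal N$, let $\vw_k$ be its projection onto $T_{\vP_k}M^m$. For large $k$, the map $w\mapsto\vw_k$ is an isomorphism onto the variations of $\vP_k$ modulo tangential ones. By Step 2,
\[
D^2\!\Area(\vP_k)(\vw_k,\vw_k)=D^2\!\Area(\vS_\infty)(w,w)+o(1)\|w\|_{W^{1,2}}^2 .
\]
Put $\alpha:=|w|+|dw|$. As $\mathcal N$ is uniformly transverse to $\vP_k$, the second derivatives of $w$ and of $\vw_k$ are bounded by $C|(\nabla^2\vw_k)^\perp|+Cb_k\alpha$. Lemma~\ref{lm-var} and Young's inequality then give
\[
D^2F(\vP_k)(\vw_k,\vw_k)\ge c\,\|w\|_{W^{2,2}}^2-C\int_\Sigma b_k^4\,\alpha^2\ge c\,\|w\|_{W^{2,2}}^2-C\|w\|_{W^{1,6}}^2\ge-C\|w\|_{W^{1,2}}^2 .
\]
Here we used the $L^6$ bound on $b_k$ and the compactness of the embedding $W^{2,2}\subset W^{1,6}$. Consequently
\[
D^2A^{\sigma_k}(\vP_k)(\vw_k,\vw_k)\ge D^2\!\Area(\vS_\infty)(w,w)-o(1)\|w\|_{W^{1,2}}^2 .
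\]
The form $D^2\!\Area(\vS_\infty)$ is coercive for the $W^{1,2}$ norm on the sum of its positive eigenspaces, which has codimension $(\Ind+\Null)(\vS_\infty)$. For large $k$, the form $D^2A^{\sigma_k}(\vP_k)$ is positive definite on the corresponding subspace. This proves (\ref{usc}). \fin

\pf{Proof of Theorem~\ref{th-usc}(ii).} Let $\mathcal C$ be the class of $W^{2,4}$ immersions $\vP:T^2\to\R^4/\Z^4$ such that $\int\vP^*(dx_1\wedge dx_2)=1$ and whose normal bundle has nonzero Euler number. This class is open and closed for $C^1$ convergence.

Whitney constructed an immersion $\R^2\to\R^4$ with a single transverse double point which is the standard inclusion outside a disc. Scale it by $\sqrt\sigma$ and insert it in the torus $\{x_3=x_4=0\}$. The result has normal Euler number $\pm2$, so it belongs to $\mathcal C$, and its energy is at most $1+C\sigma$.

By the theorem of Langer and Breuning and the weak lower semi-continuity of $F$, the energy $A^\sigma$ has a minimizer $\vP_\sigma$ in $\mathcal C$. It is a critical point, and hence is smooth after reparametrization. The form $dx_1\wedge dx_2$ is a calibration, so $\Area(\vP_\sigma)\ge1$. Thus $\sigma^2F(\vP_\sigma)\le C\sigma$ and $\Area(\vP_\sigma)\to1$.

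By Theorem~\ref{th-lsc}, a subsequence bubble tree converges to some $\vS_\infty$ of area $1$, which is calibrated by $dx_1\wedge dx_2$. Each of its components is a holomorphic map onto a translate of $\{x_3=x_4=0\}$, with area equal to its degree. So $\vS_\infty$ is a diffeomorphism onto one such torus, and $(\Ind+\Null)(\vS_\infty)=2$.

Translations preserve $A^\sigma$, so the constant vector fields lie in the kernel of $D^2A^\sigma(\vP_\sigma)$. Suppose that a constant field $a\neq0$ were everywhere tangent to $\vP_\sigma$. Then $\II(a,\cdot)=0$, so the shape operators commute. By the Ricci equation the normal bundle would be flat, and its Euler number would vanish. Hence the constant fields are independent modulo tangential ones, and $\Null^\sigma(\vP_\sigma)\ge4>2$. \fin

\appendix
\section{Appendix}

Explicit formulas for the derivatives of $F$ are given in the appendix of \cite{R3}. We need only their structure.

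\begin{Lma}\label{lm-var}
Let $\vw$ be a variation of an immersion $\vP$, let $\alpha:=|\vw|+|d\vw|$, and let $\perp$ denote the projection onto the normal bundle of $\vP$ in $M^m$. Then, with constants depending only on $M^m\subset\R^Q$,
\begin{align*}
DF(\vP)\vw&=\int_\Sigma\big[4b^2\langle\II,\nabla^2\vw\rangle+O(b^4\alpha)\big]\,dv,\\
D^2F(\vP)(\vw,\vw)&=\int_\Sigma\big[4b^2|(\nabla^2\vw)^\perp|^2+8\langle\II,\nabla^2\vw\rangle^2+O(b^3\alpha|\nabla^2\vw|+b^4\alpha^2)\big]\,dv .
\end{align*}
\fin
\end{Lma}

\pf{Proof of Lemma~\ref{lm-var}.} Let $\vP_t:=\pi_M(\vP+t\vw)$, and work at the center of normal coordinates for $g_{\vP}$. The second fundamental form $\II_t$ is the normal projection of $\p^2\vP_t$. This projection, the inverse metric and the area element are smooth functions of $(\vP_t,d\vP_t)$, so their $j$-th derivatives at $t=0$ are $O(\alpha^j)$ for $j=1,2$. At $t=0$ we also have
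\[
|\p^2\vP_t|\le Cb,\qquad\p_t\p^2\vP_t=\nabla^2\vw,\qquad|\p_t^2\p^2\vP_t|\le C(\alpha|\nabla^2\vw|+b\,\alpha^2).
\]
Hence $\p_t\II_t=(\nabla^2\vw)^\perp+O(b\alpha)$ and $\p_t^2\II_t=O(\alpha|\nabla^2\vw|+b\alpha^2)$. Differentiating $(1+|\II_t|^2_{g_t})^2\,dv_t$ once and twice gives the two formulas. \fin

\medskip

The next lemma is proved by applying the Lasry--Lions regularization \cite{LL} to a Brenier potential.

\begin{Lma}\label{lm-convex}
For every bounded Borel set $E\subset\R^2$ there is a convex function $\Gamma\in C^{1,1}(\R^2)$ such that $|\nabla\Gamma|\le|E|^{1/2}$, $0\le D^2\Gamma\le I$, and $\Delta\Gamma\ge1$ almost everywhere on $E$. \fin
\end{Lma}

\pf{Proof of Lemma~\ref{lm-convex}.} We may assume $|E|=\pi R^2>0$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vi}, there is a convex $R$-Lipschitz function $\psi$ on $\R^2$, whose gradient transports $E$ to $B_R$, such that the pointwise Hessian satisfies $\det D^2\psi=1$ almost everywhere on $E$. Set
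\[
\psi^+(y):=\sup_z\big[\psi(y+z)-\tfrac12|z|^2\big],\qquad\Gamma(x):=\inf_z\big[\psi^+(x+z)+\tfrac12|z|^2\big].
\]
Both functions are convex and $R$-Lipschitz, and $\Gamma\ge\psi$. The Legendre transform of $f:=\frac12|x|^2-\psi$ is $\frac12|y|^2+\psi^+$. The convex envelope of $f$ is therefore $f^{**}=\frac12|x|^2-\Gamma$. In particular $\Gamma\in C^{1,1}$ and $0\le D^2\Gamma\le I$.

Let $x\in E$ be a point at which $\Gamma$ and $\psi$ are twice differentiable and $\det D^2\psi=1$. If $\Gamma(x)=\psi(x)$, then $D^2\Gamma(x)\ge D^2\psi(x)$, so $\Delta\Gamma(x)\ge2$. Otherwise $f^{**}(x)<f(x)$. Since $f$ is continuous and superlinear, $f^{**}$ is then affine on an open segment containing $x$. So $1$ is an eigenvalue of $D^2\Gamma(x)$, and $\Delta\Gamma(x)\ge1$. \fin

\medskip

The last lemma is a form of Allard's strong constancy lemma \cite{Al2}.

\begin{Lma}\label{lm-allard}
Let $f_i$ be nonnegative measures supported in a fixed disc of $\R^2$ which converge weakly to $f\in L^1$. Assume that $|\int\dv\xi\,df_i|\le\delta_i\|D\xi\|_\infty+C\|\xi\|_\infty$ for all $\xi\in C^1_c(\R^2,\R^2)$, where $\delta_i\to0$. Then $f_i\to f$ in total variation. \fin
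\end{Lma}

\pf{Proof of Lemma~\ref{lm-allard}.} By the Hahn--Banach theorem, $\nabla f_i=\dv Y_i+\beta_i$, where the measures $Y_i$ have vanishing mass and the measures $\beta_i$ have bounded mass. After a cut-off they are supported in a fixed disc. Total variation is lower semi-continuous, so we may mollify at a sufficiently small scale and assume that all these objects are smooth. With the Newtonian potential,
\[
f_i=\Delta^{-1}\dv\dv Y_i+\Delta^{-1}\dv\beta_i .
\]
The first term tends to $0$ in distributions, and also in measure by the Calder\'on--Zygmund weak $(1,1)$ estimate. The second is the convolution of $\beta_i$ with $x/2\pi|x|^2$. It is precompact in $L^1_{loc}$, so it converges to $f$ in $L^1_{loc}$. Thus $f_i\to f$ in measure. As $f_i\ge0$ and $\int f_i\to\int f$, the convergence holds in $L^1$. \fin

\end{document}
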